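\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{nota}[thm]{Notation}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\inj}{\hookrightarrow}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\lr}{{\rm lr}}
\newcommand{\fl}{{\rm fl}}

\begin{document}

\title[Finite quotients of Nori's group scheme]{On the finite quotients of Nori's fundamental group scheme of an affine curve}
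\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Abhyankar's conjecture from finite groups to finite group schemes with solvable identity component and arbitrary group of components. On any smooth affine curve over an algebraically closed field of positive characteristic, such a group scheme is a quotient of Nori's fundamental group scheme if and only if its maximal linearly reductive quotient is one.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $U$ be the complement of $n\ge 1$ points in a smooth connected projective curve over $k$, of genus $g$ and $p$-rank $\gamma$. Abhyankar conjectured in \cite{Ab} that a finite group is a quotient of the \'etale fundamental group $\pi_1(U)$ as soon as its maximal quotient of order prime to $p$ is one. This was proved by Raynaud \cite{Ra} for the affine line and by Harbater \cite{Ha} in general. Nori's fundamental group scheme $\pi^N(U,x)$ \cite{No} classifies torsors under all finite group schemes, and one wishes to know its finite quotients as well. The groups of order prime to $p$ are here replaced by the linearly reductive group schemes. Writing $G^{\lr}$ for the maximal linearly reductive quotient of a finite group scheme $G$, Abhyankar's statement becomes
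\begin{equation}\label{1.1}
G \text{ is a quotient of } \pi^N(U,x)\iff G^{\lr}\text{ is a quotient of }\pi^N(U,x).
\end{equation}

For local, that is connected, group schemes, this problem is due to Otabe \cite{O1}. He treats local group schemes by commutative d\'evissage, and he realizes over the affine line the Frobenius kernels of simply connected semisimple groups \cite{O1} and, for $p>5$, the simple non-commutative local group schemes \cite{O2}. He studies the right hand side of \eqref{1.1} in \cite{O3}. The present note is concerned with group schemes which are neither \'etale nor local.

Our main theorem (see Theorem \ref{thm5.3}) says that \eqref{1.1} holds for every $U$, in every characteristic, whenever the identity component $G^0$ is solvable. There is no condition on the group of components, nor on its action on $G^0$. We deduce it from an extension of Pop's theorem on embedding problems \cite{Po}. Let $G\surj\bar G$ be a surjection of arbitrary finite group schemes, with kernel $K$. If $K^0$ is solvable and $K^{\lr}=1$, then every surjection $\pi^N(U,x)\surj \bar G$ lifts to a surjection onto $G$ (see Theorem \ref{thm5.1}).

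We also prove \eqref{1.1} for a class of group schemes with non-solvable identity component (see Theorem \ref{thm6.3}). We do not prove it for all finite group schemes; Remarks \ref{rmks6.4} say what is left out.

It is not enough to put the \'etale and the local case side by side. Write $G=G^0\rtimes H$ with $H$ a finite group. A surjection onto $G$ defines an $H$-covering $V\to U$, and every character of order $p$ of $G^0$ defines a logarithmic differential form on $V$. These forms make up a finite $H$-module $A(V)$. So a given $V$ supports only a bounded amount of characters, and one has to find an \'etale covering for which $A(V)$ is large in prescribed directions. The theorem of Raynaud and Harbater gives no information on this.

The proof has two steps. In Section 3 we show that $A(V)$ is the only obstruction to lifting a surjection through a solvable local kernel (Theorem \ref{thm3.1}). The argument is a flat version of Serre's \cite{Se}. It is close to Otabe's for $H=1$, and the criterion resembles those of Pacheco and Stevenson \cite{PS} and of Borne \cite{Bo} for \'etale coverings of projective curves. In Section 4 we show that, keeping the prime to $p$ part of $V$ fixed, one can make $A(V)$ contain any semisimple module on whose simple summands the $p$-elements of $H$ do not all act trivially (Theorem \ref{thm4.1}). Since $A(V)$ is a projective module, this amounts to constructing many unramified $p$-coverings of the compactification of $V$. We obtain them by gluing, along a common Sylow subgroup, coverings for conjugate subgroups of an auxiliary group. The gluing technique is that of Raynaud and Pop. The form we need is proved in Appendix A.

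\section{Finite group schemes and logarithmic forms}

Throughout, $U=X\setminus S$ is as in the introduction, $x\in U(k)$ is fixed, and $\pi=\pi^N(U,x)$. For a finite group scheme $G$ over $k$, the homomorphisms $\pi\to G$ correspond to the isomorphism classes of $G$-torsors over $U$ with a $k$-point above $x$ (\cite[Chapter II]{No}). Such pointed torsors have no non-trivial automorphisms. The image of a homomorphism is the smallest subgroup scheme to which the pointed torsor reduces. By a surjection we mean a faithfully flat homomorphism, and by an $H$-covering a torsor under the finite group $H$.

As $k$ is algebraically closed, one has
$$G=G^0\rtimes H,\qquad H=G(k).$$
A subgroup scheme $E\subset G$ which surjects onto $H$ is of the form $E^0\rtimes H$. The character group $\X(G^0)=\Hom(G^0,\G_m)$ is a finite abelian $p$-group on which $H$ acts. We write $D(M)$ for the diagonalizable group scheme with character group $M$, and $p(H)$ for the subgroup generated by the elements of $p$-power order of $H$. One says that $H$ is {\it quasi-$p$} if $p(H)=H$.

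By Nagata's theorem (\cite[IV, \S3]{DG}), $G$ is linearly reductive if and only if $G^0$ is diagonalizable and $p$ does not divide the order of $H$. Hence
\begin{equation}\label{2.1}
G^{\lr}=D\big(\X(G^0)^{p(H)}\big)\rtimes H/p(H).
\end{equation}

The following remark expresses the independence of the \'etale and the local part; compare \cite{EHS} for proper varieties.

\begin{lem}\label{lem2.1}
Let $\bar G=\bar G^0\rtimes\bar H$ be a finite group scheme and let $H\surj\bar H$ be a surjection of finite groups. Two surjections $\pi\surj\bar G$ and $\pi\surj H$ which agree in $\bar H$ define a surjection $\pi\surj \bar G\times_{\bar H}H$.
\end{lem}
\begin{proof}
The fiber product is $\bar G^0\rtimes H$. The image is of the form $E^0\rtimes H$, and $E^0=\bar G^0$ because the image surjects onto $\bar G$.
\end{proof}

On a smooth curve over $k$, let $\nu$ be the \'etale sheaf $\sO^\times/\sO^{\times p}$. By means of $d\log$ and of the Cartier operator $C$, it sits in an exact sequence
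\begin{equation}\label{2.2}
0\to\nu\to\Omega^1\xrightarrow{1-C}\Omega^1\to 0.
\end{equation}

\begin{nota}
Let $V\to U$ be a connected $H$-covering, $\bar V$ its smooth compactification, and $\Sigma=\bar V\setminus V$ with its reduced structure. We set
$$A(V)=H^0(V,\nu)=H^0(\bar V,\Omega^1(\Sigma))^{C=1}.$$
This is a finite $\F_p[H]$-module. Taking residues, one sees that $A(U)$ has dimension $\gamma+n-1$.
\end{nota}

The projectivity statement below goes back to Nakajima's work \cite{Na}.

\begin{prop}\label{prop2.3}
Let $M$ be a finite $\F_p[H]$-module, and let $D(M)_V$ be the twist of $D(M)$ by $V\to U$. Then
$$H^1_{\fl}(U,D(M)_V)=\Hom_H(M,A(V)),\qquad H^2_{\fl}(U,D(M)_V)=0.$$
The $\F_p[H]$-module $A(V)$ is projective, and it is dual to $H^1_c(V,\F_p)$.
\end{prop}
\begin{proof}
Let $\sL$ be the local system on $U$ attached to $M^\vee$, so that $D(M)_V=\mu_p\otimes\sL$. By the Kummer sequence, the derived direct image of $\mu_p$ on the small \'etale site is $\nu[-1]$. Thus
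$$H^i_{\fl}(U,D(M)_V)=H^{i-1}(U,\nu\otimes\sL).$$
For $i=1$ this is $(A(V)\otimes M^\vee)^H$, which is the first formula.

The sheaf $\Omega^1\otimes_{\F_p}\sL$ is coherent and $U$ is affine, so \eqref{2.2} gives $H^2(U,\nu\otimes\sL)=0$. Therefore $H^1(U,\nu\otimes\sL)$ is a right exact functor of $M^\vee$. Its value on $\F_p[H]$ is $H^2_{\fl}(V,\mu_p)$. This group vanishes, as ${\rm Pic}(V)$ is divisible and ${\rm Br}(V)=0$. The second formula follows. It implies that $M\mapsto\Hom_H(M,A(V))$ is exact. So $A(V)$ is injective, hence projective.

Finally, let $j:V\inj\bar V$. The exact sequence
$$0\to j_!\F_p\to\sO(-\Sigma)\xrightarrow{F-1}\sO(-\Sigma)\to0$$
identifies $H^1_c(V,\F_p)$ with $H^1(\bar V,\sO(-\Sigma))^{F=1}$. The operators $F$ and $C$ are adjoint under Serre duality, so their spaces of fixed vectors are dual to each other.
\end{proof}

\section{Lifting a surjection through a solvable local kernel}

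Let $G=G^0\rtimes H$, and let $V\to U$ be a connected $H$-covering. We say that $V$ is {\it large for $G$} if
\begin{equation}\label{3.1}
\dim_{\F_p}\Hom_H(M,\X(G^0))\le\dim_{\F_p}\Hom_H(M,A(V))
\end{equation}
for every simple $\F_p[H]$-module $M$. In this case $V$ is also large for the quotient of $G$ by any local normal subgroup scheme. This section is devoted to the following criterion.

\begin{thm}\label{thm3.1}
Let $R\subset G$ be a solvable local normal subgroup scheme. Let $\bar\varphi:\pi\surj G/R$ be a surjection, and let $V\to U$ be the $H$-covering it defines. Then $\bar\varphi$ lifts to a surjection $\pi\surj G$ if and only if $V$ is large for $G$.
\end{thm}

We first recall how one lifts through a commutative local normal subgroup scheme $N\subset G$. Set $\bar G=G/N$, let $\bar\varphi:\pi\to\bar G$ correspond to the torsor $\bar P$, and let $N_{\bar\varphi}$ be the twist of $N$ by $\bar P$. The liftings of $\bar P$ to a $G$-torsor form a gerbe banded by $N_{\bar\varphi}$. Each lifting has exactly one $k$-point above the given point of $\bar P$. Hence the obstruction to lifting $\bar\varphi$ lies in $H^2_{\fl}(U,N_{\bar\varphi})$, and if it vanishes, the liftings form a principal homogeneous space under $H^1_{\fl}(U,N_{\bar\varphi})$.

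Suppose that $G=N\rtimes\bar G$. The sections $s:\bar G\to G$ then form the group $Z^1(\bar G,N)$ of crossed homomorphisms, and $s\mapsto s\circ\bar\varphi$ is a map
\begin{equation}\label{3.2}
\delta: Z^1(\bar G,N)\to H^1_{\fl}(U,N_{\bar\varphi}).
\end{equation}
It is functorial in $N$, hence additive. It is injective if $\bar\varphi$ is surjective.

Suppose moreover that $N=D(M)$ for an $\F_p[H]$-module $M$, with $\bar G^0$ acting trivially. A crossed homomorphism is trivial on $H$, since $N(k)=1$. So it is the same as an $H$-equivariant homomorphism $\bar G^0\to N$, that is
\begin{equation}\label{3.3}
Z^1(\bar G,D(M))=\Hom_H(M,\X(\bar G^0)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
Assume that there is a surjective lifting $\varphi$. We apply \eqref{3.2} to $\varphi$ and to $D(M)\rtimes G$. By \eqref{3.3} and Proposition \ref{prop2.3}, the injectivity of $\delta$ yields \eqref{3.1}.

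Conversely, assume that $V$ is large for $G$. By induction on the order of $R$, we may assume that $R=N$ is a minimal non-trivial normal subgroup scheme of $G$. Its derived group and its Frobenius kernel are normal in $G$. So $N$ is commutative of height one. Let $\mathfrak n$ be its Lie algebra. The image of the $p$-th power map of $\mathfrak n$ is a $G$-stable restricted subalgebra, so it is $0$ or $\mathfrak n$. This leaves two cases.
\begin{itemize}
\item[(a)] $N\cong\alpha_p^r$ is the Frobenius kernel of the vector group $\mathfrak n$, on which $\bar G=G/N$ acts linearly.
\item[(b)] $N\cong\mu_p^r$. Its automorphism group scheme is \'etale, so $G^0$ acts trivially, and $N=D(M)$ for a simple $\F_p[H]$-module $M$.
\end{itemize}
In case (a), let $\sE$ be the vector bundle on $U$ attached to $\mathfrak n$. Then $N_{\bar\varphi}$ is the kernel of the Frobenius morphism of vector groups $\sE\to F^*\sE$. As $U$ is affine, we obtain
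\begin{equation}\label{3.4}
H^1_{\fl}(U,N_{\bar\varphi})=H^0\big(U,\sE\otimes(F_*\sO_U/\sO_U)\big),\qquad H^2_{\fl}(U,N_{\bar\varphi})=0.
\end{equation}
In case (b), the group $H^2_{\fl}(U,N_{\bar\varphi})$ vanishes by Proposition \ref{prop2.3}. So in both cases $\bar\varphi$ has a lifting.

Let $\varphi$ be a lifting which is not surjective, and let $E$ be its image. Then $G=NE$. The subgroup scheme $E\cap N$ is normalized by $E$ and by $N$, and is not equal to $N$. So it is trivial. Therefore $\varphi=s\circ\bar\varphi$ for a section $s:\bar G\to G$. If there is no section, every lifting is surjective. Otherwise we write $G=N\rtimes\bar G$, and it remains to see that $\delta$ is not surjective.

In case (a), the field $k$ acts on $N$ by $\bar G$-equivariant endomorphisms, so $\delta$ is $k$-linear. Its source is contained in $\mathfrak n\otimes k[\bar G]$ and has finite dimension. Its target has infinite dimension by \eqref{3.4}.

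In case (b), one has $G^0=N\times\bar G^0$, so $\X(G^0)=M\oplus\X(\bar G^0)$. Hence
$$\dim\Hom_H(M,\X(\bar G^0))<\dim\Hom_H(M,\X(G^0))\le\dim\Hom_H(M,A(V)).$$
By \eqref{3.3} and Proposition \ref{prop2.3}, the outer terms are the dimensions of the source and of the target of $\delta$.
\end{proof}

\section{\'Etale coverings with many logarithmic forms}

Let $\Pi$ be a normal subgroup of $H$. If $\Pi$ acts trivially on $M$, then Proposition \ref{prop2.3} shows that $\Hom_H(M,A(V))$ depends only on $V/\Pi$. We now prove that, when $\Pi$ is quasi-$p$, this is the only constraint which bounds the simple submodules of $A(V)$.

\begin{thm}\label{thm4.1}
Let $H$ be a finite group, $\Pi\subset H$ a normal quasi-$p$ subgroup, and $V'\to U$ a connected $H/\Pi$-covering. Let $W$ be a finite semisimple $\F_p[H]$-module with $W^\Pi=0$. Then there is a connected $H$-covering $V\to U$ such that $V/\Pi\cong V'$ as $H/\Pi$-coverings, and such that $W$ embeds in $A(V)$.
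\end{thm}
\begin{proof}
Let $Q$ be a Sylow $p$-subgroup of $\Pi$, and let $\Gamma$ be its normalizer in $H$. By Sylow's theorem, $\Gamma\to H/\Pi$ is surjective. The profinite group $\pi_1(U)$ is projective (\cite{Se}), so the homomorphism defining $V'$ lifts to
$$\psi:\pi_1(U)\to\Gamma.$$

Set $E=W\rtimes H$. For $w\in W^Q$, the subgroup $w\Pi w^{-1}$ of $E$ is quasi-$p$ and has $Q$ as a Sylow $p$-subgroup. We claim that these subgroups generate $W\rtimes\Pi$. They generate $W_1\rtimes\Pi$, where $W_1$ is the $\Pi$-submodule spanned by the elements $hw-w$ with $h\in\Pi$ and $w\in W^Q$. By Clifford's theorem, $W$ is a sum of simple $\Pi$-modules, and none of them is trivial. Each contains a non-zero vector fixed by the $p$-group $Q$. This vector is not fixed by $\Pi$. So each of these simple modules meets $W_1$ non-trivially, and $W_1=W$.

We now apply Theorem \ref{thmA1}. Over an algebraically closed extension $\kappa$ of $k$, it yields a connected $E$-covering $Y\to U_\kappa$ with $Y/(W\rtimes\Pi)\cong V'_\kappa$. Moreover, above each $s\in S$ there is a point $y_s\in\bar Y$ whose stabilizer lies in $H$. Set $V_\kappa=Y/W$.

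All stabilizers of points of $\bar Y$ meet $W$ trivially, so $\bar Y\to\bar V_\kappa$ is a $W$-covering. The orbit $Hy_s$ maps bijectively to the fiber of $\bar V_\kappa$ above $s$. These orbits form an $H$-equivariant trivialization of $\bar Y\to\bar V_\kappa$ along $\Sigma$. A $W$-covering of $\bar V_\kappa$ trivialized along $\Sigma$ is a class in $H^1_c(V_\kappa,W)$. So we have obtained an element of
$$H^1_c(V_\kappa,W)^H=\Hom_H\big(W^\vee,H^1_c(V_\kappa,\F_p)\big).$$
This homomorphism is injective, because $Y$ is connected. By Proposition \ref{prop2.3}, applied over $\kappa$, its dual is a surjection $A(V_\kappa)\surj W$ from a projective module. The algebra $\F_p[H]$ is symmetric, so the largest semisimple quotient of a projective module is isomorphic to its largest semisimple submodule. We conclude that
$$W\inj A(V_\kappa).$$

It remains to come back to $k$. The image of $W$ is a finite set of differential forms, each of which is Zariski locally of the form $d\log f$. The covering $V_\kappa$, the isomorphism $V_\kappa/\Pi\cong V'_\kappa$, and these forms together with their local expressions are defined over a finitely generated $k$-subalgebra of $\kappa$. At a general $k$-point of its spectrum, the covering remains connected and the forms remain distinct. The fiber at such a point is the required $V$.
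\end{proof}

\section{The quotients with solvable identity component}

We combine the two preceding sections.

\begin{thm}\label{thm5.1}
Let $G\surj\bar G$ be a surjection of finite group schemes, with kernel $K=K^0\rtimes\Pi$. Assume that
\begin{itemize}
\item[(i)] $\Pi$ is quasi-$p$;
\item[(ii)] every $\Pi$-invariant character of $G^0$ is trivial on $K^0$;
\item[(iii)] $K^0$ is solvable.
\end{itemize}
Then every surjection $\bar\varphi:\pi\surj\bar G$ lifts to a surjection $\pi\surj G$.
\end{thm}

By \eqref{2.1}, conditions (i) and (ii) hold if $K^{\lr}=1$. They also hold if $\bar G=G^{\lr}$. We isolate the part of the proof which does not use (iii).

\begin{lem}\label{lem5.2}
Under assumptions {\rm (i)} and {\rm (ii)}, $\bar\varphi$ lifts to a surjection $\pi\surj G/K^0$ whose $H$-covering $V$ is large for $G$.
\end{lem}
\begin{proof}
One has $\bar G(k)=H/\Pi$ and
$$G/K^0=\bar G\times_{H/\Pi}H.$$
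Let $V'$ be the $H/\Pi$-covering defined by $\bar\varphi$. Let $W$ be the sum of those simple submodules $M$ of $\X(G^0)$ for which $M^\Pi=0$. Choose $V$ as in Theorem \ref{thm4.1}, and a point of $V$ above the given point of $V'$. By Lemma \ref{lem2.1}, we obtain a surjection $\pi\surj G/K^0$ lifting $\bar\varphi$.

Let $M$ be a simple $\F_p[H]$-module. If $M^\Pi=0$, then
$$\Hom_H(M,\X(G^0))=\Hom_H(M,W),$$
and \eqref{3.1} follows from $W\inj A(V)$. Otherwise $\Pi$ acts trivially on $M$, since it is normal in $H$. Then (ii) gives
$$\Hom_H(M,\X(G^0))=\Hom_H(M,\X(G^0/K^0)).$$
By the necessity part of Theorem \ref{thm3.1}, applied to $G/K^0$ with $R=1$, the covering $V$ is large for $G/K^0$. So \eqref{3.1} holds in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5.1}]
Apply Lemma \ref{lem5.2}, and then Theorem \ref{thm3.1} with $R=K^0$.
\end{proof}

The case $\bar G=G^{\lr}$ is our main theorem.

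\begin{thm}\label{thm5.3}
Let $U$ be a smooth connected affine curve over an algebraically closed field $k$ of characteristic $p>0$, and let $x\in U(k)$. Let $G$ be a finite group scheme over $k$ with solvable identity component. Then $G$ is a quotient of $\pi^N(U,x)$ if and only if $G^{\lr}$ is one. More precisely, every surjection onto $G^{\lr}$ lifts to a surjection onto $G$.
\end{thm}

When $G^{\lr}$ is a direct product of its local and \'etale parts, the condition is numerical.

\begin{cor}\label{cor5.4}
Let $G=G^0\rtimes H$ with $G^0$ solvable, and assume that $H$ acts trivially on $\X(G^0)^{p(H)}$. Then $G$ is a quotient of $\pi^N(U,x)$ if and only if $H/p(H)$ can be generated by $2g+n-1$ elements and $\X(G^0)^{p(H)}$ can be generated by $\gamma+n-1$ elements.
\end{cor}
\begin{proof}
By Grothendieck's description of the prime to $p$ fundamental group (\cite[XIII, 2.12]{SGA1}), the first condition says that there is a connected $H/p(H)$-covering $V'\to U$. We apply Theorem \ref{thm3.1} to $G^{\lr}\to H/p(H)$. Only the trivial module $M=\F_p$ matters in \eqref{3.1}, and the invariants of $A(V')$ are $A(U)$. So $V'$ is large for $G^{\lr}$ exactly when the second condition holds. We conclude by Theorem \ref{thm5.3}.
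\end{proof}

\section{Some quotients with non-solvable identity component}

In this section we show how to insert local quotients of the fundamental group scheme of the affine line into the previous construction.

It is convenient to describe local torsors by cocycles. Let $L$ be a finite local group scheme, and let $q$ be a power of $p$ such that $f^q=0$ for all $f$ in the augmentation ideal of $k[L]$. Let $V=\Spec B$ be a smooth connected affine curve, and set
$$\widetilde V=\Spec B^{1/q},\qquad Z=\widetilde V\times_V\widetilde V.$$
If $P\to V$ is an $L$-torsor, the $q$-th power of a function on $P$ lies in $B$. This gives a $V$-morphism $\widetilde V\to P$, which is unique as $\widetilde V$ is reduced. Hence the $L$-torsors on $V$ correspond to the cocycles $c:Z\to L$, and the torsor reduces to a subgroup scheme if and only if $c$ factors through it.

We say that a morphism to $L$ {\it generates} $L$ if it factors through no proper subgroup scheme. Let $V\to U$ be a connected $H$-covering and let $H$ act on $L$. The liftings of $\pi\surj H$ to $L\rtimes H$ correspond to the $H$-equivariant cocycles $Z\to L$. A lifting is surjective if and only if its cocycle generates $L$.

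For $v\in V(k)$, let $Z_m(v)\subset Z$ be the preimage of $\Spec B/\mathfrak m_v^m$. The $B$-module $\sO(Z)$ is projective of finite rank, so it embeds in its completion at $v$. Therefore, if $c$ generates $L$, so does its restriction to $Z_m(v)$ for $m$ large.

Finally, let $T$ be a finite local $k$-scheme. A morphism $T\to L$ generates $L$ if and only if, for some $r$, the product morphism $T^r\to L$ induces an injection on functions. Indeed, the schematic images of these morphisms increase and stabilize at a subgroup scheme. So in a family of morphisms $T\to L$, generating $L$ is an open condition.

\begin{prop}\label{prop6.1}
Let $L$ be a finite local quotient of $\pi^N(\A^1,0)$. Let $\mathbf A$ be a smooth connected affine group acting on $L$, and let $\Gamma$ be a finite group scheme acting on $L$ through a homomorphism $\Gamma\to\mathbf A$. Then every surjection $\pi\surj\Gamma$ lifts to a surjection $\pi\surj L\rtimes\Gamma$.
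\end{prop}
\begin{proof}
We take $q$ large enough for $L\rtimes\Gamma^0$. Write $\Gamma=\Gamma^0\rtimes H$. The given surjection consists of an $H$-covering $V$ and of an $H$-equivariant cocycle $b:Z\to\Gamma^0$ generating $\Gamma^0$. By assumption, there is also a cocycle
$$\theta(y_1,y_2)\in L\big(k[y_1,y_2]/(y_1^q-y_2^q)\big)$$
on the affine line which generates $L$.

The $\mathbf A$-torsor on $U$ induced by the $\Gamma$-torsor is trivial over $k(U)$. Indeed, this holds for the reductive quotient of $\mathbf A$ by the theorem of Steinberg and Borel--Springer (\cite[8.6]{BS}), and the unipotent radical of $\mathbf A$ is split. So the torsor is trivial over a dense open subset $U_1\subset U$. A trivialization is an $H$-equivariant morphism $a:\widetilde V|_{U_1}\to\mathbf A$ whose two pull-backs to $Z|_{U_1}$ satisfy $a_1=b\,a_2$.

Let $y\in\sO(U)^{1/q}$, with pull-backs $y_1,y_2$ to $Z$. The relation $a_1=b\,a_2$ shows that
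\begin{equation}\label{6.1}
c=a_1\big(\theta(y_1,y_2)\big)\cdot b
\end{equation}
is an $H$-equivariant cocycle over $U_1$ with values in $L\rtimes\Gamma^0$. Choose a non-zero $d\in\sO(U)$ which clears the denominators in the matrix of $a$ acting on the augmentation ideal of $k[L]$. The morphism $\theta$ maps this ideal into $(y_1,y_2)$. Hence $c$ extends to all of $Z$ as soon as $d$ divides $y$.

Let $v_0,v_1\in V(k)$ lie above two distinct points of $U_1$ at which $d$ does not vanish. Choose $m$ so that $b$ generates $\Gamma^0$ on $Z_m(v_1)$, and so that $\theta$ generates $L$ modulo $y_1^{qm}$. Choose $y$ divisible by $d$, such that $y^q$ has a simple zero at $v_0$ and a zero of order at least $qm$ at $v_1$. For $\lambda\in k^\times$, let $c_\lambda$ be the cocycle \eqref{6.1} attached to $\lambda y$.

One has $c_\lambda=b$ on $Z_m(v_1)$. So the subgroup scheme generated by $c_\lambda$ contains $\Gamma^0$, and is of the form $L_\lambda\rtimes\Gamma^0$. In particular $c_\lambda b^{-1}$ factors through $L_\lambda$. At $v_0$, the function $y$ is a local parameter on $\widetilde V$, and we regard $a$ as a power series in $y$. After the substitution $y_i\mapsto\lambda^{-1}y_i$, the restriction of $c_\lambda b^{-1}$ to $Z_m(v_0)$ becomes
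$$a(\lambda^{-1}y_1)\big(\theta(y_1,y_2)\big).$$
This is polynomial in $\lambda^{-1}$, and for $\lambda^{-1}=0$ it generates $L$. Hence $L_\lambda=L$ for general $\lambda$.
\end{proof}

\begin{defn}\label{defn6.2}
A finite group scheme $G$ is {\it admissible} if there is a chain
$$1=G_0\subset G_1\subset\ldots\subset G_r=G^0$$
of normal subgroup schemes of $G$ such that, for each $i$, either $G_{i+1}/G_i$ is solvable, or $G/G_i\to G/G_{i+1}$ is of the form $L\rtimes\Gamma\to\Gamma$ as in Proposition \ref{prop6.1}.
\end{defn}

\begin{thm}\label{thm6.3}
The equivalence \eqref{1.1} holds for every admissible $G$ and every smooth connected affine curve $U$.
\end{thm}
\begin{proof}
Assume that $G^{\lr}$ is a quotient of $\pi$. By Lemma \ref{lem5.2}, there is a connected $H$-covering $V$ which is large for $G$, and hence for all $G/G_i$. We lift $\pi\surj H=G/G_r$ successively to the $G/G_i$, by Theorem \ref{thm3.1} or by Proposition \ref{prop6.1}.
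\end{proof}

\begin{rmks}\label{rmks6.4}
1) By \cite{O1}, one may take for $L$ a Frobenius kernel of a simply connected semisimple group, and for $\mathbf A$ its adjoint group. For $p>5$ one may take, by \cite{O2}, any non-commutative simple local group scheme $L$, and for $\mathbf A$ the reduced identity component of its automorphism group scheme.\\[.2cm]
2) Definition \ref{defn6.2} restricts the non-solvable layers of $G^0$ in three ways. Such a layer must be known to occur over the affine line, the extension by it must split, and the action on it must factor through a smooth connected group. We do not know how to remove these restrictions, and \eqref{1.1} for arbitrary $G$ is not settled here.
\end{rmks}

\begin{appendix}
\section{Gluing coverings along a $p$-group}

The method of this appendix is due to Raynaud \cite{Ra} and Pop \cite{Po}; see also \cite{Ha}. We give the proof because the control of the stabilizers is essential in Section 4. We use two results as they stand. The first is Raynaud's theorem \cite{Ra} that every quasi-$p$ group is the group of a connected covering of $\A^1_k$. The second is that a finite rigid analytic cover of a projective curve is algebraic (\cite[Chapter 4]{FvdP}).

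Let $\kappa$ be the completion of an algebraic closure of $k((\tau))$.

\begin{thm}\label{thmA1}
Let $E$ be a finite group, $\Gamma\subset E$ a subgroup, and $Q$ a normal $p$-subgroup of $\Gamma$. Let $E_1,\ldots,E_m$, with $m\ge1$, be quasi-$p$ subgroups of $E$, each having $Q$ as a Sylow $p$-subgroup, which generate a normal subgroup $N$ of $E$. Let $\psi:\pi_1(U)\to\Gamma$ induce a surjection onto $E/N$. Then there is a connected $E$-covering $Y\to U_\kappa$ such that
\begin{itemize}
\item[(i)] $Y/N$ is the $E/N$-covering defined by $\psi$;
\item[(ii)] above each point of $S$, there is a point of $\bar Y$ whose stabilizer lies in $\Gamma$.
\end{itemize}
\end{thm}

We fix some notation. Choose $t\in\sO(U)$ with a simple zero at $x$. It identifies the residue disc of $x$ in $X_\kappa^{\rm an}$ with the open unit disc. Choose distinct $a_1,\ldots,a_m\in k\tau$, and consider in this disc the affinoids
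$$\Delta=\{|t|\le|\tau|\},\quad \Delta_i=\{|t-a_i|\le|\tau|^2\},\quad C_i=\{|t-a_i|=|\tau|^2\}.$$
Let $\Omega$ be the complement in $X_\kappa^{\rm an}$ of the open discs $\Delta_i\setminus C_i$. Let $U^*$ be the complement in $U_\kappa$ of their centers, which we still denote by $a_i$.

\begin{lem}\label{lemA2}
Let $\sQ$ be a finite \'etale group scheme of $p$-power order on $U^*$. Then the restriction map
$$H^1(U^*,\sQ)\to\prod_iH^1(C_i,\sQ)$$
is surjective.
\end{lem}
\begin{proof}
We first observe that $\sO(U^*)$ is dense in $\prod_i\sO(C_i)$. Its closure contains $\kappa[t]$, hence $\sO(\Delta)$. Since $U$ is affine, $\sO(U^*)$ contains a function whose only pole on $U_\kappa$ is a simple pole at $a_i$. So the closure contains the functions $1/(t-a_i)$. Density now follows from Runge's theorem on the projective line.

Suppose that $\sQ$ is a local system of $\F_p$-vector spaces, and let $\sE=\sQ\otimes_{\F_p}\sO$. By the Artin--Schreier sequence, $H^2(U^*,\sQ)=0$, and the groups $H^1$ in question are the cokernels of $F-1$ on $\sE(U^*)$ and on $\sE(C_i)$. The image of $F-1$ on $\sE(C_i)$ is open, as $\sum_jF^j$ converges near $0$. Since $\sE(U^*)$ is dense in $\prod_i\sE(C_i)$, the lemma holds in this case.

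In general, let $\mathcal Z$ be the $p$-torsion of the center of $\sQ$. Given torsors on the $C_i$, induction provides a $\sQ/\mathcal Z$-torsor on $U^*$ which restricts to their quotients. It lifts to a $\sQ$-torsor, as $H^2(U^*,\mathcal Z)=0$. On each $C_i$, this lifting differs from the given torsor by a $\mathcal Z$-torsor. We correct it by the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA1}]
By Raynaud's theorem, there is a connected $E_i$-covering $Y_i\to\A^1_k=\Spec k[w]$. Pull it back by $w\mapsto w^e$, with $e$ prime to $p$ and sufficiently divisible. It remains connected, since $E_i$ is quasi-$p$, and by Abhyankar's lemma its inertia groups at infinity become $p$-groups. One of them lies in $Q$. So we may assume that over $k((1/w))$, the covering $Y_i$ is induced from a $Q$-covering.

Setting $w=(t-a_i)/\tau^3$, we view $Y_i$ as a covering of $\Delta_i=\{|w|\le|\tau|^{-1}\}$. It is connected, because it has good connected reduction over $\{|w|\le1\}$. On $C_i$ one has $|1/w|<1$, so $k((1/w))$ maps to $\sO(C_i)$. Hence $Y_i|_{C_i}$ is induced from a $Q$-covering $T_i\subset Y_i|_{C_i}$.

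Let $P_0$ be the $\Gamma$-covering of $U^*$ defined by $\psi$, and let $\sQ$ be the twist of $Q$ by $P_0$. As $P_0$ comes from a covering of $U$ defined over $k$, it is trivial on $\Delta$. We fix a trivialization; it identifies $\sQ$ with $Q$ there. By Lemma \ref{lemA2}, there is a $\sQ$-torsor $T$ on $U^*$ with $T|_{C_i}\cong T_i$ for all $i$. Then $P=T\times^{\sQ}P_0$ is a $\Gamma$-covering of $U^*$ with $P/Q=P_0/Q$. Over $\Delta\cap\Omega$ it is induced from the $Q$-covering $T$.

Normalizing $X_\kappa$ in $P\times^\Gamma E$, we obtain a finite cover of $\Omega$, branched only above $S$. On $\Delta_i$ we have the covering $Y_i\times^{E_i}E$. On $C_i$, both restrict to $T_i\times^QE$. The subsets $\Omega,\Delta_1,\ldots,\Delta_m$ form an admissible covering of $X_\kappa^{\rm an}$. So these pieces glue to a finite cover $\bar Y\to X_\kappa$, which is algebraic. Its restriction $Y$ to $U_\kappa$ is an $E$-covering.

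Property (ii) holds because $S\subset\Omega$. The quotient $Y/N$ is induced from $P_0/Q$ on $\Omega$, and it is extended over the $\Delta_i$ by means of the fixed trivialization of $P_0$. This gives (i).

It remains to see that $Y$ is connected. The affinoid $\Delta\cap\Omega$ is connected, so a connected component $T^0$ of $T|_{\Delta\cap\Omega}$ surjects onto it. Hence $T^0$ meets each $T_i\subset Y_i$. The connected component of $Y$ containing $T^0$ therefore contains all the $Y_i$. Its stabilizer contains all the $E_i$, and thus $N$. Since $Y/N$ is connected, this stabilizer is $E$.
\end{proof}
\end{appendix}

\end{document}
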